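\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{note}[thm]{Notation}
\newtheorem{para}[thm]{}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\NL}{NL}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\title{On the Griffiths-Harris Conjecture in Every Even Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

By the theorem of Noether and Lefschetz, the Picard number of a very general surface of degree $d\ge 4$ in $\PP^3$ is one. For a smooth hypersurface $X\subset\PP^{2k+1}$, the role of the Picard number is played by the \emph{Hodge rank}
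\[\rho(X):=\dim_\QQ\big(H^{2k}(X,\QQ)\cap H^{k,k}(X)\big),\]
which is again one for a very general $X$ of large degree. A basic question is how many conditions it takes to make $\rho(X)$ large. Let $U_d$ be the space of degree $d$ forms $F$ defining a smooth hypersurface $X_F\subset\PP^{2k+1}$, and put
\[\NL_{r,d}:=\{F\in U_d \mid \rho(X_F)\ge r\}.\]
This is a countable union of closed subvarieties \cite{CDK}. We write $c_d(r)$ for the least codimension of an irreducible subvariety of $U_d$ contained in $\NL_{r,d}$.

The case $r=2$ is well understood. For surfaces, Green \cite{Gr} and Voisin \cite{Vo} showed that $c_d(2)=d-3$, and that for $d\ge5$ only the surfaces containing a line attain this value. For any $k$ and large $d$, Otwinowska \cite{Ot1,Ot2} showed that the largest family consists of the hypersurfaces containing a $k$-plane. Movasati \cite{Mo} obtained the corresponding bound for components through the Fermat hypersurface whenever $d\ge 2+2/k$.

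For surfaces and $3\le r\le d$, Griffiths and Harris \cite{GH} conjectured that
\[c_d(r)=(r-1)(d-3)-\binom{r-3}{2},\]
the value given by $r-1$ lines in a plane. Dan \cite{Da} proved this for $d\gg r$. His proof rests on Otwinowska's description of Hodge loci of codimension at most $bd^k/k!$, which requires $d\ge Cb^{2^{2k+1}}$ \cite[Th\'eor\`eme 1]{Ot2}. It therefore reaches $r$ of order $d^{1/8}$. We are not aware of a determination of $c_d(r)$ for $k\ge2$ and $r\ge3$.

In this article we solve the problem of Griffiths and Harris in every even dimension, for large degree and the whole range of $r$. Put
\[N_d(r):=\binom{d+k+1}{k+1}-\binom{d-r+k+2}{k+1}-(r-1)(k+1)-k(k+2).\]
For $k=1$ this is the number above. We prove (in Theorem \ref{main1}):

\begin{thm}\label{A}
For every $k\ge1$ there is a $d_0$ such that $c_d(r)=N_d(r)$ for all $d\ge d_0$ and all $3\le r\le d$. The hypersurfaces containing $r-1$ distinct $k$-planes that lie in a common $\PP^{k+1}$ form a component of $\NL_{r,d}$ of this codimension. If $k\ge2$ or $r\ge5$, it is the only such component.
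\end{thm}

The method also determines $c_d(r)$ asymptotically for $r$ up to a constant times $d^2$. For $i=\alpha d+\beta$ with $0\le\beta<d$, put $\nu(i):=\alpha+\beta$. We prove (in Theorem \ref{main2}):

\begin{thm}\label{B}
Fix $k\ge1$. For $d$ large and $d<r\le d^2/\big((k+2)4^{k+2}\big)$,
\[c_d(r)=\sum_{i=0}^{r-2}\binom{d-\nu(i)+k}{k}+O\big(rd^{k-1}+d^k\log d\big).\]
\end{thm}

The sum has order $rd^k$, so the relative error is $O(d^{-1}\log d)$, uniformly in $r$. We do not make $d_0$ explicit, and we do not obtain an exact formula for $r>d$ (see \ref{quadric}).

There are two difficulties. For $k\ge2$ the Hodge classes are not known to be algebraic. Moreover, the codimensions involved have order up to $d^{k+2}$, far outside the range of \cite{Ot2}. The following statement deals with both.

\begin{thm}\label{C}
Let $d$ be large and $q:=\lfloor (d-5)/4\rfloor$. Let $L\subset U_d$ be an irreducible closed subvariety of codimension $c<\binom{q+k+2}{k+2}$, and let $F\in L$ be very general. Then the Hodge classes in $H^{2k}(X_F,\QQ)$ are spanned by the class of a linear section and the components of a $k$-dimensional subvariety of degree $O(c/d^k)$.
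\end{thm}

See Theorem \ref{cycles}. The strategy is Otwinowska's \cite{Ot2}: differentiate the periods to all orders, deduce that the class stays Hodge on a linear system, and conclude by monodromy. We replace her regularity estimates by a lemma of linear algebra (Lemma \ref{square}), which produces the linear system directly from the tangent space of $L$. We then bound the Hilbert function of the resulting cycles from below (Proposition \ref{hilb}). To obtain the exact value in Theorem \ref{A} when $r$ is comparable to $d$, we show that almost all the cycles lie in one $\PP^{k+1}$, and apply Lemma \ref{square} a second time to remove the others.

\section{Introduction to higher Hodge loci}

\begin{para}
This section fixes the notation and collects the facts on periods and linear cycles that we need.
\end{para}

\begin{note}\label{not}
The integer $k\ge1$ is fixed and $d$ is always large in terms of $k$. All constants, including those in $O(\cdot)$, depend only on $k$. The symbol $o(\cdot)$ refers to $d\to\infty$, uniformly in all other data. We set $\binom ab=0$ for $a<b$, and
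\[q:=\lfloor (d-5)/4\rfloor,\qquad p:=2q+1,\qquad\text{so that } d-2p\ge3.\]
Let $S=\CC[x_0,\dots,x_{2k+1}]$ and $\PP=\PP^{2k+1}$, so $U_d$ is open in $S_d$. The product of two subspaces of $S$ means the span of the products of their elements, and $V(\cdot)$ denotes the zero set in $\PP$. For a closed subset $Z\subset\PP$, we write $I_Z(m)\subset S_m$ for the forms vanishing on $Z$ and $h_Z(m):=\dim S_m/I_Z(m)$. The hyperplane class is $\xi$. A \emph{Hodge class} is a rational class of type $(k,k)$.
\end{note}

\begin{defi}\label{vg}
Let $L\subset U_d$ be an irreducible closed subvariety. Choose a countable algebraically closed field $\kappa\subset\CC$ over which $L$ is defined. We call $F\in L$ \emph{very general} if
\begin{enumerate}[(a)]
\item $F$ lies on no proper closed subset of $L$ defined over $\kappa$, and
\item every Hodge class of $X_F$ stays Hodge under parallel transport to a neighbourhood of $F$ in $L$.
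\end{enumerate}
On a small ball in the smooth locus of $L$, these conditions exclude countably many proper analytic subsets, so such points exist. By (a), $F$ is a smooth point of $L$, and $\kappa(F)$ has transcendence degree $\dim L$ over $\kappa$. Whenever $L$ is given, $F$ denotes a very general point and
\[X:=X_F,\qquad T:=T_FL\subset S_d,\qquad c:=\codim L.\]
\end{defi}

\begin{para}\label{periods}
Let $\gamma\in H^{2k}(X,\QQ)_{\prim}$, and let $\sigma$ be the tube in $\PP\setminus X$ over a cycle Poincar\'e dual to $\gamma$. Let $\Omega$ be a generator of $H^0(K_\PP(2k+2))$. For $G$ near $F$ and $B\in S_{jd-2k-2}$, put
\[\langle B\rangle_{j,G}:=\int_\sigma\frac{B\,\Omega}{G^j}.\]
By Griffiths \cite{Gri}, the residues of the forms $B\Omega/G^k$ span the $(k+1)$-st step of the Hodge filtration on $H^{2k}(X_G,\CC)_{\prim}$. Hence the transport of $\gamma$ to $X_G$ is a Hodge class if and only if $\langle B\rangle_{k,G}=0$ for all $B$. The derivative of $\langle B\rangle_{j,G}$ in the direction $g\in S_d$ is $-j\langle Bg\rangle_{j+1,G}$.
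\end{para}

\begin{lem}\label{planes}
Let $Z,Z'$ be $k$-planes in a smooth hypersurface $X$ of degree $d$, meeting in dimension $m\ge-1$. Then
\[[Z]_{\prim}\cdot[Z']_{\prim}=-(1-d)^{m+1}/d.\]
In particular, $X$ contains only finitely many $k$-planes.
\end{lem}

\begin{proof}
This is a well known case of the excess intersection formula \cite[\S6.3]{Fu}. The excess bundle $T_X/(T_Z+T_{Z'})$ on $Z\cap Z'$ has rank $m$ and total Chern class $(1+\xi)^{m+1}/(1+d\xi)$. So $Z\cdot Z'=(1-(1-d)^{m+1})/d$. Since $[Z]_{\prim}=[Z]-\xi^k/d$, the formula follows. It shows that distinct $k$-planes have distinct classes, so no $k$-plane moves in $X$.
\end{proof}

\section{Hodge locus and linear systems}

\begin{para}
Here we attach to $L$ a linear system through $F$ on which all Hodge classes of $X$ persist, and we show that these classes are supported on its base locus.
\end{para}

\subsection{Higher derivatives of periods}

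\begin{defi}
For a smooth point $G$ of $L$, put
\[\fb(G):=\{P\in S_p\mid P\cdot S_{d-q-1}\subset T_GL\cdot S_q\},\qquad \fb:=\fb(F).\]
These spaces form an algebraic vector bundle over a dense open subset of $L$ defined over $\kappa$. This subset contains $F$.
\end{defi}

\begin{prop}\label{persist}
Let $A:=\fb^2\cdot S_{d-2p}\subset S_d$. Every primitive Hodge class $\gamma$ of $X$ stays Hodge on a neighbourhood of $F$ in the affine space $F+A$.
\end{prop}

\begin{proof}
Let $\Delta$ be a neighbourhood of $F$ in $L$ on which $\gamma$ is Hodge and the $\fb(G)$ form a bundle. We claim that for all $j\ge0$, $G\in\Delta$ and $P_1,\dots,P_{2j}\in\fb(G)$,
\begin{equation}\label{van}
\langle P_1\cdots P_{2j}B\rangle_{k+j,G}=0\quad\text{for every form $B$ of the appropriate degree.}
\end{equation}
For $j=0$ this is \ref{periods}. Assume it for $j$, and take $P_1,\dots,P_{2j+2}\in\fb(G)$. Extend $P_1,\dots,P_{2j}$ to local holomorphic sections of the bundle. Apply (\ref{van}) with the constant form $B=P_{2j+1}B'$, and differentiate at $G$ in a direction $g\in T_GL$. Each term in which some $P_i$ is differentiated still has $2j$ factors from $\fb(G)$, so it vanishes by (\ref{van}). What remains is
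\[\langle P_1\cdots P_{2j+1}\,gB'\rangle_{k+j+1,G}=0.\]
Here $B'$ is an arbitrary form of degree $kd-2k-2-p+j(d-2p)$, which is at least $q$. By the definition of $\fb(G)$, the span of the products $gB'$ therefore contains all multiples of $P_{2j+2}$ of that degree. This proves (\ref{van}) for $j+1$.

For small $H\in A$, the claim gives
\[\langle B\rangle_{k,F+H}=\sum_{j\ge0}(-1)^j\binom{k+j-1}{j}\langle BH^j\rangle_{k+j,F}=0\]
for all $B$. We conclude by \ref{periods}.
\end{proof}

\subsection{The support of a Hodge class}

\begin{prop}\label{support}
Suppose that $X\cap V(\fb)$ has dimension at most $k$. Then the Hodge classes of $X$ are spanned by $\xi^k$ and the classes of the $k$-dimensional components of $X\cap V(\fb)$.
\end{prop}

\begin{proof}
Put $V:=V(\fb)$ and let $\gamma$ be a primitive Hodge class. Let $A^\circ\subset A$ be the set of $H$ such that $F+H\in U_d$. By Proposition \ref{persist} and analytic continuation, every transport of $\gamma$ along a path in $A^\circ$ is a Hodge class. We first show that $\gamma$ is invariant under $\pi_1(A^\circ)$.

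Every $H\in A$ vanishes to order two along $V$, so $X_{F+H}$ is smooth at its points on $V$. Since $d-2p\ge3$, the space $A$ generates the $2$-jets at any point outside $V$, and the $1$-jets at any two such points. So outside a subset of codimension two in $A$, each singular hypersurface $X_{F+H}$ has just one singular point, which is a node. As $A$ is simply connected, the monodromy group is generated by the Picard-Lefschetz reflections of these nodes.

Let $G_0$ be such a member, with node $x$. Choose $H\in A$ and $B\in S_{d-2k-2}$ not vanishing at $x$, and put $G_t=G_0-tH$. In local coordinates with $G_0/H=\sum z_i^2$, the vanishing cycle $\delta$ is the real sphere $\sum z_i^2=t$, for small $t>0$. The integral over $\delta$ of the holomorphic form $\mathrm{Res}(B\Omega/G_t)$ is asymptotic to a non-zero multiple of $t^{k-1/2}$. So $\delta$ is not a Hodge class. The reflection changes a transport $\gamma'$ of $\gamma$ by $\pm(\gamma'\cdot\delta)\delta$, and this difference is a Hodge class. Hence $\gamma'\cdot\delta=0$, and $\gamma$ is invariant.

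Now let $\mathcal Y:=\{(x,H)\in\PP\times A\mid (F+H)(x)=0\}$. Its open subset $\mathcal Y'$ over $\PP\setminus V$ is a bundle of affine spaces over $\PP\setminus V$. At the remaining points, $\mathcal Y$ is smooth over $A$. So $\mathcal Y$ is smooth. By the global invariant cycle theorem \cite[4.1.1]{De}, $\gamma$ is the restriction of a class on a smooth compactification of $\mathcal Y$. The restriction of this class to $\mathcal Y'$ lies in the lowest weight part
\[W_{2k}H^{2k}(\mathcal Y',\QQ)=W_{2k}H^{2k}(\PP\setminus V,\QQ),\]
which is the image of $H^{2k}(\PP,\QQ)$ by \cite[3.2.17]{De}. Hence $\gamma-a\xi^k$ vanishes on $X\setminus V$ for some $a\in\QQ$. By Poincar\'e duality it comes from $H_{2k}(X\cap V,\QQ)$, which is spanned by the $k$-dimensional components.
\end{proof}

\begin{para}
It remains to produce elements of $\fb$. The next lemma does so by means of the classical description of the tangent space to the matrices of a given rank.
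\end{para}

\begin{lem}\label{square}
Let $m\ge q$, and let $T'\subset S_m$ be any subspace, of codimension $c'$. There is a subspace $\fa\subset S_q$ of codimension at most $c'$ such that $\fa^2\cdot S_{m-q}\subset T'\cdot S_q$.
\end{lem}

\begin{proof}
Let $W$ be the space of linear forms on $S_{m+q}$ vanishing on $T'\cdot S_q$. Each $\lambda\in W$ defines a pairing $(P,G)\mapsto\lambda(PG)$ on $S_q\times S_m$. Its right kernel contains $T'$, so its rank is at most $c'$. Choose $\lambda$ of maximal rank, with left kernel $\fa$ and right kernel $\fa'$. Then $\codim\fa\le c'$. Also $\fa\cdot S_{m-q}\subset\fa'$, because $\lambda$ vanishes on $\fa\cdot S_m$.

Suppose that $\mu(PG)\ne0$ for some $\mu\in W$, $P\in\fa$ and $G\in\fa'$. Take a maximal non-zero minor $D$ of $\lambda$, and border it by the row $P$ and the column $G$. The bordered minor of $\lambda+t\mu$ equals $t\,\mu(PG)D+O(t^2)$. This contradicts the maximality of the rank. So all of $W$ vanishes on $\fa\cdot\fa'$, and therefore $\fa^2\cdot S_{m-q}\subset\fa\cdot\fa'\subset T'\cdot S_q$.
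\end{proof}

\section{Variation of cycles}

\begin{para}
We now estimate the number of conditions that a cycle imposes on hypersurfaces and the number of parameters on which it depends. Theorem \ref{C} is proved along the way.
\end{para}

\begin{note}\label{M}
For $e,m\ge0$, put
\[M_m(e):=\sum_{i=0}^{e-1}\binom{m-\nu(i)+k}{k},\qquad M(e):=M_d(e).\]
Thus $M_m(e)$ counts the monomials of degree $m$ in $x,y,z_0,\dots,z_k$ whose exponents $\alpha,\beta$ of $x,y$ satisfy $\beta<d$ and $\alpha d+\beta<e$. For $e\le d$, we have $M(e)=h_Z(d)$ for any hypersurface $Z$ of degree $e$ in a $\PP^{k+1}$. In particular, for $s\le d$,
\begin{equation}\label{NM}
N_d(s+1)=M(s)-s(k+1)-k(k+2).
\end{equation}
\end{note}

\begin{para}
Let $Z\subset\PP$ be reduced, of pure dimension $k$ and degree $e$. Its intersection $\Gamma$ with a general $\PP^{k+1}$ consists of $e$ points. For a general hyperplane $H$ we have $h_Z(m)-h_Z(m-1)\ge h_{Z\cap H}(m)$. Applying this $k$ times gives
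\begin{equation}\label{slice}
h_Z(m)\ge\sum_{l=0}^m\binom{m-l+k-1}{k-1}h_\Gamma(l).
\end{equation}
The following bound is of the type found by Clements and Lindstr\"om \cite{CL} for monomial ideals. We write $u_+:=\max(u,0)$.
\end{para}

\begin{prop}\label{hilb}
If moreover $V(I_Z(d))$ has dimension $k$, then $h_Z(m)\ge M_m(e)$ for all $m$.
\end{prop}

\begin{proof}
Let $R/J$ be the coordinate ring of $\Gamma$ modulo a general linear form, where $R$ is a polynomial ring in $k+1$ variables. Its Hilbert function is $a(l)=h_\Gamma(l)-h_\Gamma(l-1)$. By hypothesis, the forms in $J_d$ have no common zero.

If $0<a(l)\le l$, then $a(l+1)\le a(l)$ by Macaulay's theorem \cite[4.2.10]{BH}. If equality holds, then $J_{l+1}=R_1J_l$, and these forms have a common zero by Gotzmann's persistence theorem \cite[4.3.3]{BH}. So the inequality is strict for $l\ge d-1$.

Put $a_0(l):=\#\{0\le i<e\mid\nu(i)=l\}$. Both $a$ and $a_0$ have sum $e$. Suppose that they differ, and let $l_0$ be the first index with $a(l_0)<a_0(l_0)$. Then $a(l_0)\le l_0$. Put $\alpha_0:=(l_0-d+1)_++a(l_0)$. The previous paragraph gives
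\[a(l)\le\big(\alpha_0-(l-d+1)_+\big)_+\quad\text{for } l\ge l_0.\]
The integers $\alpha d+\beta$ counted by $a_0(l_0)$ have consecutive values of $\alpha$, starting from $(l_0-d+1)_+$. One of them has $\alpha=\alpha_0$. Hence $\alpha_0\le l_0$ and $\alpha_0d<e$. The right hand side above thus counts the $i<\alpha_0d$ with $\nu(i)=l$, and is at most $a_0(l)$.

So $a\ge a_0$ before $l_0$ and $a\le a_0$ from $l_0$ on. It follows that $h_\Gamma(l)\ge\#\{0\le i<e\mid\nu(i)\le l\}$ for every $l$. Substituting in (\ref{slice}) proves the proposition.
\end{proof}

\begin{lem}\label{base}
Let $\fa\subset S_q$ have codimension $c'<\binom{q+k+2}{k+2}$. Then $X\cap V(\fa)$ has dimension at most $k$. The degree $e$ of the union of its $k$-dimensional components satisfies $e\le d^2/4$ and $e=O(c'/d^k)$.
\end{lem}

\begin{proof}
Every closed subset $Y\subset V(\fa)$ has $h_Y(q)\le c'$. By the Lefschetz hyperplane theorem, an irreducible $Y\subset X$ of dimension $k+1$ has degree divisible by $d$. Its general projection to $\PP^{k+2}$ is then a hypersurface of degree greater than $q$, so $h_Y(q)\ge\binom{q+k+2}{k+2}$. This proves the first assertion.

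Proposition \ref{hilb} now gives $M_q(e)\le c'$. Since $M_q(qd+1)=\binom{q+k+2}{k+2}$, we get $e\le qd\le d^2/4$. At least $eq/(8d)$ of the integers $0\le i<e/2$ have remainder at most $q/4$ modulo $d$. For these, $\nu(i)\le3q/4$. Hence
\[c'\ge M_q(e)\ge\frac{eq}{8d}\cdot\frac{(q/4)^k}{k!},\]
which gives the last assertion.
\end{proof}

\begin{thm}\label{cycles}
Suppose that $c<\binom{q+k+2}{k+2}$. Then the Hodge classes of $X$ are spanned by $\xi^k$ and the classes of irreducible $k$-dimensional subvarieties of total degree at most $\min(d^2/4,\,O(c/d^k))$. Any union $Z$ of some of these subvarieties satisfies $h_Z(d)\ge M(\deg Z)$.
\end{thm}

\begin{proof}
Apply Lemma \ref{square} to $T\subset S_d$. The resulting space $\fa$ satisfies $\fa^2\cdot S_1\subset\fb$, so $V(\fb)\subset V(\fa)$. The theorem follows from Lemma \ref{base} and Propositions \ref{support} and \ref{hilb}.
\end{proof}

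\begin{note}
For $Z\subset X$ reduced of pure dimension $k$, let $\tau(Z)$ be the transcendence degree over $\kappa$ of the field of definition of its components. A $k$-plane has $\tau\le(k+1)^2$.
\end{note}

\begin{lem}\label{count}
Let the components of $Z$ have degrees $e_1,e_2,\dots$.
\begin{enumerate}[(i)]
\item The codimension of $T\cap I_Z(d)$ in $I_Z(d)$ is at most $c+\tau(Z)-h_Z(d)$. In particular, $c\ge h_Z(d)-\tau(Z)$.
\item $\tau(Z)\le C_1\sum e_i^{k+1}$ for a constant $C_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The Zariski closure of $F$ in $U_d$ over that field of definition has dimension at least $\dim L-\tau(Z)$, and lies in $L\cap I_Z(d)$. Its tangent space at $F$ lies in $T\cap I_Z(d)$.

(ii) We may assume that $Z$ is irreducible, of degree $e$. Choose coordinates over $\kappa$ such that $Z$ misses $V(x_0,\dots,x_k)$. For each $i>k$, the projection of $Z$ by $(x_0:\dots:x_k:x_i)$ is a hypersurface, with an equation $f_i$ of degree at most $e$ that is monic in $x_i$. Then $Z$ is a component of $V(f_{k+1},\dots,f_{2k+1})$. So $\tau(Z)\le(k+1)\binom{e+k+1}{k+1}$.
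\end{proof}

\begin{lem}\label{growth}
There is a constant $C_2$ such that, for $e,E\ge0$ with $e+E\le d^2/4$,
\[E\cdot\min(E,d)^k\le C_2\big(M(e+E)-M(e)\big)+4(e/d+1)d^k.\]
\end{lem}

\begin{proof}
Each $i=\alpha d+\beta$ in $[e,e+E)$ contributes at least $(d-\alpha-\beta)_+^k/k!$ to $M(e+E)-M(e)$, and has $\alpha\le d/4$. If $E\ge d$, at least $E/8$ of these $i$ have $\beta\le d/4$, which suffices. If $4(e/d+1)\le E<d$, then $\alpha\le E/4$ and the remainders $\beta$ are distinct. So at least $E/2$ of the $i$ have $d-\alpha-\beta\ge E/4$, which again suffices. If $E<4(e/d+1)$, the inequality is trivial.
\end{proof}

\section{The Griffiths-Harris conjecture in every even dimension}

\begin{para}
In this last section we construct the large families and then prove Theorems \ref{A} and \ref{B}. Throughout, $s:=r-1$.
\end{para}

\begin{prop}\label{upper}
Let $s=w(d-1)+j$ with $0\le w,j\le d-2$. Then $c_d(s+1)\le M(s+w)$.
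\end{prop}

\begin{proof}
Let $\zeta_0,\dots,\zeta_{d-1}$ be the roots of $\zeta^d=-1$. Put $l_\alpha=x_0-\zeta_\alpha x_1$ and $m_\beta=x_2-\zeta_\beta x_3$. Let $\Lambda\cong\PP^{k+2}$ be defined by $x_{2i}=\zeta_0x_{2i+1}$ for $2\le i\le k$. The $k$-planes $Z_{\alpha\beta}:=\Lambda\cap V(l_\alpha,m_\beta)$ lie on the Fermat hypersurface. Let $Z$ be the union of those with $\alpha d+\beta<wd+j=s+w$. On $\Lambda$, the ideal of $Z$ contains
\[\prod_{\alpha\le w}l_\alpha,\qquad \prod_{\alpha<w}l_\alpha\prod_{\beta<j}m_\beta,\qquad\prod_{\beta<d}m_\beta,\]
with leading monomials $x_0^{w+1}$, $x_0^wx_2^j$ and $x_2^d$. So $h_Z(d)\le M(s+w)$.

On any smooth hypersurface of degree $d$ containing $Z$, Lemma \ref{planes} gives
\[[Z_{\alpha\beta}]_{\prim}\cdot[Z_{\alpha'\beta'}]_{\prim}=-\frac{(1-d)^{k-1}}{d}\,(1-d\delta_{\alpha\alpha'})(1-d\delta_{\beta\beta'}).\]
The matrix $(1-d\delta_{\alpha\alpha'})$ of size $d-1$ is negative definite. Hence the $s$ components of $Z$ with $\beta\ne d-1$ have independent primitive classes. Thus the non-empty set $I_Z(d)\cap U_d$ lies in $\NL_{s+1,d}$.
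\end{proof}

\begin{lem}\label{coplanar}
For $2\le s\le d-1$, let $L_s\subset U_d$ be the set of forms whose restriction to some $\PP^{k+1}$ is divisible by a product of $s$ linear forms. Then $L_s$ is closed, irreducible, defined over $\QQ$, contained in $\NL_{s+1,d}$, and of codimension $N_d(s+1)$.
\end{lem}

\begin{proof}
The choices of a $\PP^{k+1}$ and $s$ hyperplanes in it form an irreducible projective variety of dimension $k(k+2)+s(k+1)$. Each choice imposes $M(s)$ linear conditions. So $L_s$ is closed, irreducible and defined over $\QQ$. It contains the Fermat form.

The $s$ linear factors are distinct. Indeed, a form $l^2G_0+l_1G_1+\dots+l_kG_k$, with $l$ and the $l_i$ linear, is singular at the common zeros of the $2k+1$ forms $l,l_1,\dots,l_k,G_1,\dots,G_k$. So each member of $L_s$ contains $s$ distinct $k$-planes, pairwise meeting in dimension $k-1$. As above, their primitive classes are independent. By Lemma \ref{planes}, each member arises from only finitely many choices. The codimension now follows from (\ref{NM}).
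\end{proof}

\begin{para}\label{setup}
In the next two propositions, $2\le s\le d-1$ and $L\subset\NL_{s+1,d}$ is irreducible and closed, with $c\le N_d(s+1)$. Then $c<M(s)=O(sd^k)$. By Theorem \ref{cycles}, $X$ contains distinct irreducible $k$-dimensional subvarieties $Z_1,\dots,Z_s$ of total degree at most $C_0s$, for a constant $C_0$. Every union $Z$ of some of them has $h_Z(d)\ge M(\deg Z)$.
\end{para}

\begin{prop}\label{small}
There is a constant $\eta>0$ such that, if $s\le\eta d$, then $c=N_d(s+1)$. If moreover $k\ge2$ or $s\ge4$, then $L=L_s$.
\end{prop}

\begin{proof}
Let $Z=\bigcup Z_i$ have degree $s+E$, and take $\eta\le1/(2C_0)$. Then $h_Z(d)\ge M(s)+E(d/2)^k/k!$. The non-linear $Z_i$ have total degree at most $2E$. So Lemma \ref{count} gives
\[0>c-M(s)\ge Ed^k\Big(\frac1{2^kk!}-2C_1(C_0\eta)^k\Big)-C_1\eta d.\]
For $\eta$ small this forces $E=0$, so all $Z_i$ are $k$-planes. If they lie in one $\PP^{k+1}$, then $F\in L_s$. Hence $L\subset L_s$, and $L=L_s$ by Lemma \ref{coplanar}.

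Let $k\ge2$, and suppose that they do not lie in one $\PP^{k+1}$. Then either two of them meet in dimension at most $k-2$, or three of them contain a common $\PP^{k-1}$ and span a $\PP^{k+2}$. The Hilbert function in degree $d$ of the union of these two or three planes is at least
\[2\binom{d+k}{k}-\binom{d+k-2}{k-2}\qquad\text{or}\qquad\binom{d+k}{k}+2\binom{d+k-1}{k}.\]
These numbers exceed $M(2)$ and $M(3)$, respectively, by $\binom{d+k-2}{k-1}\ge d$. Adding a $k$-plane to $i$ others raises the Hilbert function in degree $d$ by at least $\binom{d-i+k}{k}$, since some product of $i$ linear forms vanishes on the others but not on it. Hence $h_Z(d)\ge M(s)+d$. For $\eta$ small, $\tau(Z)\le(k+1)^2s<d$. So $c>M(s)$, a contradiction.

For $k=1$ we count as Dan does in \cite[\S5]{Da}. Let $n_i$ be the number of $j<i$ such that $Z_j$ meets $Z_i$. The ideal of $s$ lines is $s$-regular \cite{DS}, and the lines lie on a smooth surface. Hence
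\[h_Z(d)=\chi(\mathcal O_Z(d))=s(d+1)-\sum n_i.\]
Also $\tau(Z)\le\sum(4-\min(n_i,2))$. As $n_i\le i-1$, we get
\[c\ge s(d-3)-\sum(n_i-2)_+\ge s(d-3)-\binom{s-2}{2}=N_d(s+1).\]
If $s\ge4$, equality requires $n_s=s-1$ for every ordering of the lines. So they meet pairwise, and are coplanar or concurrent. Concurrent lines lie in a tangent plane of $X$. In both cases $L=L_s$.
\end{proof}

\begin{prop}\label{large}
If $s\ge\eta d$, then $L=L_s$.
\end{prop}

\begin{proof}
\emph{Step 1: almost all $Z_i$ are linear.} All but $O(\sqrt d)$ of the $Z_i$ have degree at most $\sqrt d$. Their union $Z$ has $\tau(Z)=O(d^{1+k/2})$ by Lemma \ref{count}. Hence $M(\deg Z)\le M(s)+o(d^{k+1})$, and Lemma \ref{growth} gives $\deg Z\le s+o(d)$. As $Z$ has $s-o(d)$ components, the number $e$ of $k$-planes among the $Z_i$ is $s-o(d)$.

\emph{Step 2: almost all lie in one $\PP^{k+1}$.} Let $Z'$ be the union of these $e$ planes, and $\Gamma$ its section by a general $\PP^{k+1}$. Let $e-u$ be the largest number of collinear points in $\Gamma$.

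A set of at most $2l+1$ points, no $l+2$ of them collinear, imposes independent conditions on forms of degree $l$. This is \cite[Proposition 1]{EGH}, applied after a general projection to $\PP^2$. It follows that
\[h_\Gamma(l)\ge\min(e,\,2l+1,\,l+1+u).\]
Indeed, if $e-u\le l+1$, any subset of that size will do. Otherwise, take $l+1$ points on a line containing $e-u$ points of $\Gamma$, and $\min(l,u)$ points off it.

Replacing $h_\Gamma(l)$ by $\min(e,l+1)$ on the right of (\ref{slice}), with $m=d$, gives $M(e)$. We have $h_\Gamma(l)\ge\min(e,l+1)$ for all $l$, with a surplus of at least $\min(u,e/3)$ for $e/3\le l\le e/2$. So, for a constant $C_3>0$,
\[h_{Z'}(d)\ge M(e)+C_3d^k\min(u,e/3).\]
On the other hand, $h_{Z'}(d)\le c+O(d)\le M(e)+o(d^{k+1})$. Thus $u=o(d)$.

Suppose that three distinct $k$-planes $Z_1,Z_2,Z_3$ meet a general $(k+1)$-plane $\Theta$ in collinear points. The triples $(y_1,y_2,\Theta)$ with $y_i\in Z_i\cap\Theta$ and $y_1\ne y_2$ form an irreducible variety, which dominates both the Grassmannian and $Z_1\times Z_2$. So a general line joining $Z_1$ to $Z_2$ meets $Z_3$. For general $y_1\in Z_1$, the $(k+1)$-plane spanned by $y_1$ and $Z_3$ then contains $Z_2$. It equals the span of $Z_2$ and $Z_3$, which therefore contains $Z_1$.

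Hence $e-u=s-o(d)$ of our planes lie in one $\Pi=V(l_1,\dots,l_k)\cong\PP^{k+1}$. Call their union $Z''$.

\emph{Step 3: the other classes come from cycles of small degree.} We have $h_{Z''}(d)=M(s)-o(d^{k+1})$ and $\tau(Z'')=O(d)$. By Lemma \ref{count}, $T\cap I_{Z''}(d)$ has codimension $o(d^{k+1})$ in $I_{Z''}(d)$. Consequently
\[T':=\{G\in S_{d-1}\mid l_1G,\dots,l_kG\in T\}\]
has codimension $o(d^{k+1})$ in $S_{d-1}$. Apply Lemma \ref{square} to $T'$. The resulting space $\fa$ satisfies $l_i\,\fa^2\cdot S_{d-q-1}\subset T\cdot S_q$, that is, $l_i\,\fa^2\subset\fb$ for all $i$. So $V(\fb)\subset\Pi\cup V(\fa)$.

By Lemma \ref{base}, $X\cap V(\fa)$ has dimension at most $k$. The union $Y$ of its $k$-dimensional components not contained in $\Pi$ has degree $t=o(d)$. Also $\Pi\not\subset X$, by the Lefschetz hyperplane theorem, and $\xi^k$ is a combination of the components of $X\cap\Pi$. By Proposition \ref{support}, the components of $X\cap\Pi$ and of $Y$ span all Hodge classes. So $F|_\Pi$ is a product of $s-t+1$ non-constant forms, say of degrees $d_0,\dots,d_{s-t}$.

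\emph{Step 4: the final count.} The pair $(\Pi,F|_\Pi)$ has transcendence degree over $\kappa$ at most
\begin{equation}\label{convex}
k(k+2)+1+\sum_i\Big(\binom{d_i+k+1}{k+1}-1\Big).
\end{equation}
By strict convexity, this is largest exactly when all the $d_i$ but one are equal to $1$. Its value is then $h_\Pi(d)-N_d(s-t+1)$.

Once $\Pi$, $F|_\Pi$ and $Y$ are given, $F$ lies in an affine subspace of $S_d$ of codimension $h_{\Pi\cup Y}(d)$. Some linear form vanishes on $\Pi$ and on no component of $Y$, so this codimension is at least $h_\Pi(d)+h_Y(d-1)$. Comparing transcendence degrees, we obtain
\begin{equation}\label{final}
c\ge N_d(s-t+1)+h_Y(d-1)-\tau(Y).
\end{equation}
By Proposition \ref{hilb}, Lemma \ref{count} and (\ref{NM}), respectively,
\[h_Y(d-1)\ge t\binom{d-t+k}{k},\qquad \tau(Y)\le C_1t^{k+1},\]
\[N_d(s+1)-N_d(s-t+1)\le t\binom{d-s+t+k}{k}.\]
Since $s\ge\eta d$ and $t=o(d)$, these give
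\[0\ge c-N_d(s+1)\ge t\,\frac{d^k}{k!}\big(1-(1-\eta)^k-o(1)\big).\]
So $t=0$ and (\ref{final}) is an equality. Hence (\ref{convex}) takes its largest value, and $F|_\Pi$ has $s$ linear factors. Thus $F\in L_s$, and $L=L_s$ as before.
\end{proof}

\begin{thm}\label{main1}
For $d$ large and $3\le r\le d$, we have $c_d(r)=N_d(r)$, and $L_{r-1}$ is a component of $\NL_{r,d}$ of this codimension. If $k\ge2$ or $r\ge5$, it is the only one.
\end{thm}

\begin{proof}
Combine Lemma \ref{coplanar} with Propositions \ref{small} and \ref{large}.
\end{proof}

\begin{thm}\label{main2}
Put $\lambda:=1/\big((k+2)4^{k+2}\big)$. For $d$ large and $d<r\le\lambda d^2$,
\[c_d(r)=M(r-1)+O\big(rd^{k-1}+d^k\log d\big).\]
\end{thm}

\begin{proof}
Each term of the sum defining $M$ is $O(d^k)$. So Proposition \ref{upper} gives $c_d(r)\le M(s)+O(sd^{k-1})$. Counting monomials as in \ref{M}, it also gives
\[c_d(r)\le\big(1-(1-\lambda)^{k+2}+o(1)\big)\frac{d^{k+2}}{(k+2)!}<\binom{q+k+2}{k+2},\]
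because $1-(1-\lambda)^{k+2}<(k+2)\lambda=4^{-k-2}$.

Take $L\subset\NL_{r,d}$ with $c=c_d(r)$. By Theorem \ref{cycles}, $X$ contains $s$ distinct irreducible $k$-dimensional subvarieties whose total degree is $O(s)$ and at most $d^2/4$. Choose a constant $K$ with $2C_1C_2(4/K)^k\le1$. First discard the subvarieties of degree greater than $d/K$. Then, for each $i\ge1$, discard those with degree in $[2^i,2^{i+1})$ if there are fewer than $K$ of them. There remain $s'=s-O(s/d+\log d)$ subvarieties. Let $Z$ be their union, of degree $s'+E$.

If a component of $Z$ has degree $e\in[2^i,2^{i+1})$ with $i\ge1$, then $E\ge K(2^i-1)\ge Ke/4$. So every non-linear component has degree at most $(4/K)\min(E,d)$. These components have total degree at most $2E$. By Lemmas \ref{count} and \ref{growth},
\[\tau(Z)\le C_1s+2C_1(4/K)^kE\min(E,d)^k\le M(s'+E)-M(s')+O(sd^{k-1}).\]
Since $h_Z(d)\ge M(s'+E)$, we conclude that
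\[c\ge h_Z(d)-\tau(Z)\ge M(s')-O(sd^{k-1})\ge M(s)-O\big(sd^{k-1}+d^k\log d\big).\qedhere\]
\end{proof}

\begin{para}\label{quadric}
An exact formula for $r>d$ cannot come from filling one $\PP^{k+1}$ after another. In the notation of Proposition \ref{upper}, the Fermat hypersurface meets the quadric $\Lambda\cap V(x_0x_3-x_1x_2)$ in $2d$ linear spaces of dimension $k$, with $d$ in each ruling. By Lemma \ref{planes}, their primitive classes span a space of dimension $2d-1$. Hence $c_d(2d)\le M(2d)$. The configuration of Proposition \ref{upper} needs $2d+1$ planes to reach the same rank. Even if these are allowed to move, they impose $M(2d)+\binom{d+k-2}{k}-O(d)$ conditions, which is more when $k\ge2$.
\end{para}

\end{document}
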